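\documentclass[11pt]{article}

\title{\sc\Large Anti-Pinsker actions of prescribed entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsthm,enumerate}

\DeclareMathOperator{\Law}{Law}
\def\F{{\mathbb F}}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\PP{{\mathbb P}}

\newcommand{\sect}[1]{\stepcounter{section}\bigskip
\begin{center}{\sc \Roman{section}. #1}\end{center}}

\begin{document}
\maketitle

\begin{abstract}
We show that for every non-amenable sofic group and every $h>0$ there
are ``$E_0$ many'' non-isomorphic free mixing actions which have sofic
entropy $h$, have completely positive entropy, and have no Bernoulli
direct factor. The same actions work for all sofic approximations. This
answers a question of Austin, Bowen and Shriver.
\end{abstract}

\sect{Introduction}

Let $\Gamma$ be a countably infinite group. By an \emph{action} we mean
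a measure preserving action of $\Gamma$ on a standard probability space.
An action has \emph{completely positive entropy} if each of its
non-trivial factors has positive entropy. It has a \emph{Bernoulli
direct factor} if it is isomorphic to a product
$$
Y\times K^\Gamma,
$$
where $K$ is a probability space that is not a single atom.

For $\Gamma=\Z$, Ornstein and Shields \cite{os} found uncountably many
non-isomorphic actions with completely positive entropy and with the same
entropy. These actions cannot be very far from Bernoulli shifts. By
Austin's weak Pinsker theorem \cite{austin}, every free ergodic action of
an amenable group is the product of a Bernoulli shift and an action of
arbitrarily small entropy.

Bowen \cite{bowen} extended entropy to actions of sofic groups, where it
depends on a sofic approximation $\Sigma$ and is written $h_\Sigma$.
Austin and Burton \cite{ab} obtained uncountably many actions with
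completely positive entropy for sofic groups that contain an element of
infinite order. The weak Pinsker theorem, on the other hand, fails for
free groups of large rank \cite{bowen2}. Following \cite{abs}, call an
action \emph{anti-Pinsker} if it has positive entropy and no Bernoulli
direct factor at all.

\paragraph{Theorem (Austin--Bowen--Shriver, \cite{abs}.)} Let $\Gamma$ be
the free product of $d$ copies of $\Z/k\Z$, where $k>d\geq 3$. There are
a sofic approximation $\Sigma$ and an anti-Pinsker action of $\Gamma$
which has completely positive entropy with respect to $\Sigma$, and has
$h_\Sigma=(1-d/k)\log 2$.

\bigskip

They ask (\cite{abs}, \S 11.1, Question 3) whether, for a given
non-amenable group and a given $h>0$, there are uncountably many
non-isomorphic ergodic anti-Pinsker actions with completely positive
entropy and with entropy $h$, with respect to some fixed sofic
approximation.

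We answer this in terms of Borel reducibility. Let $E_0$ be the relation
of eventual agreement on $2^\N$. For an equivalence relation $E$ on a
Polish space, $E_0\leq_B E$ means that there is a Borel map $f$ such that
$s\,E_0\,s'$ holds exactly when $f(s)\,E\,f(s')$. In that case $E$ has
continuum many classes, and no Borel real-valued invariant separates
them. Our result is:

\paragraph{Theorem 1.} Let $\Gamma$ be a countable non-amenable sofic
group and let $0<h<\infty$. There is a Borel family $(X_c)$ of free
mixing actions of $\Gamma$ such that
\begin{enumerate}[(i)]
\item for every sofic approximation $\Sigma$, each $X_c$ has completely
positive entropy and $h_\Sigma(X_c)=h$;
\item no $X_c$ has a Bernoulli direct factor;
\item $E_0$ is Borel reducible to isomorphism of the $X_c$, and this
relation is not classifiable by countable structures.
\end{enumerate}

Neither hypothesis on $\Gamma$ can be dropped. Soficity is needed for (i)
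to make sense, and for amenable groups (i) and (ii) contradict Austin's
theorem.

\paragraph{Outline and organization.} The strategy is that of
T\"ornquist \cite{tornquist}, who produced $E_0$ many orbit inequivalent
actions of free groups, building on ideas of Popa \cite{popa} and Hjorth
\cite{hjorth2}. He enlarges one rigid action by a parameter from a Polish
group. Separability yields two equivalences that are close, and relative
property (T) turns closeness into equality. The relation under study
therefore has countable index over a transparent one, and a theorem of
Becker and Kechris applies.

To follow this plan we need a rigid action whose entropy is completely
positive and equal to $h$. In section II we define actions on the
solutions of a random system of linear equations. These are relatives of
Gallager's parity check codes \cite{gallager}, which also underlie
\cite{abs}. Our equations occur at all scales, and their random
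coefficients are part of the action. In section III we compare the
system with its analogue on a sofic approximation, and in section IV we
compute the entropy.

The main argument is in section V. There we make the equations check
their own coefficients, and prove a Rigidity Lemma that takes the place of
relative property (T). The actions $X_c$ are extensions of the rigid
action, indexed by the cocycles $c$ of a single transformation. We show
that isomorphism has countable index over cohomology.

\bigskip

The rigid action is of interest in itself:

\paragraph{Corollary.} For $\Gamma$ and $h$ as above, there is a free
mixing action that satisfies (i) and has only countably many
automorphisms.

\sect{A random system of equations}

From now on $\Gamma$ is non-amenable and sofic, and $\F$ is the field with
two elements. The group acts on a space $A^\Gamma$ by $(gz)(g')=z(g'g)$.

A \emph{$\Gamma$-graph} is a countable set $V$ with a permutation
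$v\mapsto gv$ for each $g\in\Gamma$, where $ev=v$. No other relation is
assumed. For $z\in A^V$ define $z^v\in A^\Gamma$ by $z^v(g)=z(gv)$. One
example is $\Gamma$ with left multiplication, where $z^g=gz$. For a
finite $F\subseteq\Gamma$, a vertex $v$ is \emph{$F$-good} if
$g\mapsto gv$ is injective on $F$ and $g(g'v)=(gg')v$ for $g,g'\in F$. A
sofic approximation is a sequence $\Sigma=(V_i)$ of finite
$\Gamma$-graphs in which, for every $F$, the proportion of $F$-good
vertices tends to $1$. (The normalization $ev=v$ does not affect entropy.)
We say ``good'' for $F$-good with $F$ sufficiently large and independent
of $i$.

By Kesten's criterion there is a finite symmetric set $S\ni e$ carrying a
symmetric probability measure whose norm in the regular representation is
at most $\frac12$. Fix an integer $M$ with
$$
2^M\geq 128M|S|^2\qquad\text{and}\qquad (M-1)\log 2>h.
$$
There is one more parameter $t\in(0,1]$, to be chosen at the end of this
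section.

\paragraph{Fingerprints.} Put $L_j=3M2^j+2$ for $j\geq1$. We fix linear
maps
$$
f_{j,r}:(\F^{L_j})^{S^j}\to\F,\qquad r\in\F^{Mj},
$$
such that each non-zero vector is sent to $1$ for at least a quarter of
all $r$. This is a small-bias family in the sense of \cite{nn}. To see
that it exists, choose the maps at random. A given vector fails with
probability at most $\exp(-2^{Mj}/8)$, and the dimension of the domain is
at most $5M(2|S|)^j\leq 2^{Mj}/8$.

A \emph{word} is a finitely supported sequence in $\F$. We identify
vectors with words by appending zeros. We apply $f_{j,r}$ to a family of
words by keeping the first $L_j$ letters of each.

\paragraph{The equations.} An \emph{environment} $\omega$ on a
$\Gamma$-graph $V$ gives each vertex $v$ a \emph{level} $J(v)\geq0$. A
vertex of level $j\geq 1$ is \emph{active}. It also receives a
\emph{seed} $r(v)\in\F^{Mj}$, a \emph{key} $a(v)\in\F^{Mj}$ and a
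\emph{spare bit} $y(v)\in\F$. In a random environment the vertices are
independent,
$$
\PP(J=0)=1-t,\qquad \PP(J=j)=t\rho_j,\qquad
\rho_j=j^{-4}\Big/\sum_{n\geq1}n^{-4},
$$
and given the level, the other data are uniform and independent. Let
$\nu$ be the law at one vertex. Its Shannon entropy $H(\nu)$ is finite,
and $\E J^2<\infty$. Let $\Omega$ be the Bernoulli shift with base $\nu$.

We place an unknown $x(v)\in\F^{MJ(v)}$ at each vertex. An active vertex
$v$ of level $j$ \emph{reads} the vertices in $S^jv$, itself among them,
and defines the linear form
$$
\ell_v(x)=\langle a(v),x(v)\rangle+f_{j,r(v)}\big((x(gv))_{g\in S^j}\big).
$$

For a finite set $D$ of active vertices, let $\ell_D=\sum_{v\in D}\ell_v$.
The \emph{size} of $D$ is the sum of its levels. We say that $D$
\emph{cancels at} $v\in D$ if $\ell_D$ does not depend on $x(v)$. The
coefficient of $x(v)$ in $\ell_D$ is $a(v)$ plus a function of the levels
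and seeds. So for $D'\subseteq D$,
\begin{equation}\label{cancel}
\PP(D\text{ cancels at all }v\in D'\mid\text{levels and seeds})
=2^{-M\,\mathrm{size}(D')}.
\end{equation}
A non-empty $D$ is \emph{degenerate} if it cancels at each of its
vertices. This depends only on $\omega|_D$. An active vertex is
\emph{kept} if it lies in no minimal degenerate set. Thus no set of kept
vertices is degenerate. In particular, the forms $\ell_v$ of the kept
vertices are linearly independent.

For $v\in D$, let $D(v)$ be the set of $w\in D$ for which there is a chain
$w=w_0,\ldots,w_n=v$ in $D$ with each $w_l$ reading $w_{l+1}$. Call $D$
\emph{rooted} if $D=D(v)$ for some $v$. Any member of $D$ that reads a
member of $D(v)$ belongs to $D(v)$. This gives:

\paragraph{Observation.} For $w\in D(v)$, the set $D$ cancels at $w$ if
and only if $D(v)$ does. In particular, minimal degenerate sets are
rooted.

\bigskip

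A \emph{pattern} is a finite set of vertices together with an assignment
of positive levels. Size, reading and rootedness make sense for patterns.
A set or pattern reads a vertex if one of its members does.

\paragraph{Lemma 1.} In any $\Gamma$-graph, at most
$(16|S|^2)^k\leq 8^{-k}2^{Mk}$ rooted patterns of size $k$ read a given
vertex $v_0$.

\begin{proof}
Such a pattern has a spanning tree in which each vertex other than the
root reads its parent. There are at most $8^k$ plane rooted trees with
positive labels of sum $k$. For each non-root $w$ of level $j$, record an
element of $S^j$ that takes $w$ to its parent. This gives at most $|S|^k$
choices. Finally record a vertex of the tree that reads $v_0$, and the
group element by which it does so. This gives at most $k|S|^k\leq(2|S|)^k$
choices. Group elements act by permutations, so these data determine the
pattern.
\end{proof}

By Lemma 1 and (\ref{cancel}), in any $\Gamma$-graph,
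\begin{equation}\label{tail}
\PP(v\text{ lies in a minimal degenerate set of size}\geq k)\leq4^{-k}.
\end{equation}
Call $v$ \emph{$k$-kept} if $1\leq J(v)\leq k$ and $v$ lies in no minimal
degenerate set of size at most $k$. At good vertices this is a fixed
condition on finitely many coordinates of $\omega^v$. It differs from
being kept with probability at most $\PP(J>k)+4^{-k}$.

Let $\kappa$ be the probability that $e$ is kept in $\Gamma$. It follows
that the expected proportion of kept vertices in $V_i$ tends to $\kappa$.
It also follows that $\kappa$ is a uniform limit of polynomials in $t$.

\paragraph{The action.} Let $b:\Omega\to\F$ be measurable. For
$\omega\in\Omega$, consider the system
$$
\ell_g(x)=b(g\omega)\qquad(g\in\Gamma\text{ kept}).
$$
By independence of the forms and compactness, its solutions form a
non-empty coset of a closed subgroup of $\prod_g\F^{MJ(g)}$. Choose
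$\omega$ at random, and then choose $x$ by Haar measure on this coset. The
law of $z=(\omega,x)$ is shift invariant, and we call the resulting action
$X(b)$. It is free, since it has $\Omega$ as a factor.

We will see that its entropy is
\begin{equation}\label{value}
H(\nu)+(M\,\E J-\kappa)\log2.
\end{equation}
This number is continuous in $t$, tends to $0$ with $t$, and exceeds $h$
at $t=1$. \emph{We fix $t\in(0,1)$ so that it equals $h$.}

\sect{The Sampling Lemma}

Fix $b$ and a sofic approximation $\Sigma=(V_i)$. An \emph{observable} is
a measurable function with finitely many values. For an observable $\xi$
and a finite $F\subseteq\Gamma$, write $\xi^F(z)=(\xi(gz))_{g\in F}$. Let
$\theta_N(z)$ be the symbol $z(e)$ if its level is at most $N$, and a new
symbol $\infty$ otherwise. An observable on $X(b)$ is \emph{local} if it
is a function of some $\theta_N^F$. Local observables are dense in
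measure. We use the same terms for $\Omega$.

Choose local functions $b_m$ on $\Omega$ that converge to $b$ in measure.
Let $m_i\to\infty$ so slowly that, for a proportion of $v\in V_i$ tending
to $1$, the map $g\mapsto gv$ is injective on the coordinates used by
$b_1,\ldots,b_{m_i}$. The \emph{model} on $V_i$ is the random pair
$z=(\omega,x)$, where $\omega$ is a random environment on $V_i$ and $x$ is
a uniformly chosen solution of
$$
\ell_v(x)=b_{m_i}(\omega^v)\qquad(v\in V_i\text{ kept}).
$$
For local $\xi$ and $Q\subseteq V_i$ we write $\xi_v=\xi(z^v)$ and
$\xi_Q=(\xi_v)_{v\in Q}$.

We write $\|\cdot\|$ for total variation distance. The next lemma says
that a sparse sample of the model tells us almost nothing about a further
vertex. Conditions of this kind were used to prove completely positive
entropy in \cite{ab} and \cite{abs}.

\paragraph{The Sampling Lemma.} Let $\xi$ be a local observable on $X(b)$
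and let $\varepsilon>0$. There is $p>0$ with the following property. Let
$v\in V_i$ be uniform, and let $Q$ contain each vertex independently with
probability $p$, where $v$, $Q$ and $z$ are independent. Then for all
large $i$,
$$
\E\,\big\|\Law(\xi_v\mid v,Q,\xi_{Q\setminus\{v\}})-\Law(\xi)\big\|
<\varepsilon.
$$

\bigskip

We will need a form of Shearer's inequality. Here $I$ denotes mutual
information.

\paragraph{Lemma 2.} If $(\zeta_v)_{v\in V_i}$ are independent discrete
random variables and $U$ is a discrete random variable, then
$\sum_vI(\zeta_{Fv};U)\leq|F|H(U)$.

\begin{proof}
Order the vertices and put $I_w=I(\zeta_w;U,\zeta_{<w})$. By independence
and the chain rule, $\sum_wI_w\leq H(U)$ and
$I(\zeta_{Fv};U)\leq\sum_{w\in Fv}I_w$. Each $w$ lies in $Fv$ for at most
$|F|$ vertices $v$.
\end{proof}

\begin{proof}[Proof of the Sampling Lemma.]
Let $\xi$ be a function of $\theta_N^F$. We argue in $V_i$ and in $\Gamma$
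at the same time. In $\Gamma$ we take $v=e$, $Q=\emptyset$ and
$z\in X(b)$.

Put $Q'=Q\setminus\{v\}$. Let $A$ and $R$ be the sets of active vertices
of level at most $N$ in $Fv$ and in $FQ'$, respectively. Given $\omega$,
the variable $\xi_v$ is a function of $x|_A$, and $\xi_{Q'}$ is a function
of $x|_R$. Call a rooted set of active vertices \emph{loose} if it cancels
at each of its vertices outside $A\cup R$.

\paragraph{Claim.} If $p$ is small enough then, given $v$, the probability
that a given vertex is read by a loose set of size greater than $k$ is at
most $2^{MN|F|}4^{-k}$.

\begin{proof}
The event $w\in FQ'$ has probability at most $|F|p$ and depends on $Q$ at
no more than $|F|$ vertices. The set of these vertices meets the
corresponding set for at most $|F|^2$ vertices $w'$. So for small $p$ and
every finite set $D_0$,
$$
\PP(D_0\subseteq FQ')\leq(|F|p)^{|D_0|/|F|^2}\leq2^{-MN|D_0|}.
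$$
Fix a rooted pattern $D$ of size $n$. Sum over the at most $2^n$
possibilities for $D_0=(D\cap R)\setminus A$, and apply (\ref{cancel}) to
$D\setminus(A\cup D_0)$. The probability that $D$ has the prescribed
levels and is loose is then at most $2^n2^{MN|F|}2^{-Mn}$. Now use Lemma 1
and sum over $n>k$.
\end{proof}

Let $\delta>0$. Using the claim twice, and then (\ref{tail}), we choose in
turn $k_1$, finite sets $F\subseteq F_1\subseteq F_2$, integers $k$ and
$m$, and finally a bound on $p$. We do this so that, in $\Gamma$ and in
$V_i$ for large $i$, the following hold with probability at least
$1-\delta$:
\begin{enumerate}[(a)]
\item $v$ is good, and each loose set that reads a vertex of $Fv$ has size
at most $k_1$ and reads only vertices of $F_1v$;
\item each loose set that reads a vertex of $F_1v$ is contained in $F_2v$;
\item each $w\in F_1v$ is kept exactly when it is $k$-kept, and the right
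hand side at $w$ is $b_m(\omega^w)$;
\item $FQ'\cap F_2v=\emptyset$.
\end{enumerate}

Fix $\omega,v,Q$ satisfying (a)--(d). A \emph{relation on} a set $B$ is a
finite set $D$ of kept vertices such that $\ell_D$ depends only on $x|_B$.
The linear forms in $x|_B$ that are constant on the solution set are
exactly these $\ell_D$. (In $\Gamma$ this is Pontryagin duality.)

Let $D$ be a relation on $A\cup R$, and let $w\in D$. By the observation,
$D(w)$ is loose. It is not degenerate, so it meets $A\cup R$. Let $D'$ be
the set of $w\in D$ for which $D(w)$ meets $A$. By (a), $D'$ reads only
vertices of $F_1v$. For the remaining $w$ the set $D(w)$ meets $R$, so by
(b) and (d), $w$ reads no vertex of $F_1v$. Hence $D'$ is a relation on
$A$ and $D\setminus D'$ is a relation on $R$. This shows that $x|_A$ and
$x|_R$ are independent.

The same argument shows that a relation on $A$ consists of vertices of
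level at most $k_1$ and reads only vertices of $F_1v$. By (c), the law of
$x|_A$ is therefore given by a fixed rule in terms of finitely many
coordinates of $\omega^v$. So there is a function $\varphi$ on $\Omega$,
depending only on the coordinates in a finite set $F_3$, such that
$$
\Law(\xi_v\mid \omega,v,Q,\xi_{Q'})=\varphi(\omega^v)
$$
with probability at least $1-\delta$. Neither $\varphi$ nor $F_3$ depends
on $p$ or $i$. In $\Gamma$ this gives $\|\E\varphi-\Law(\xi)\|\leq\delta$.

It remains to remove the conditioning on $\omega$ in $V_i$. Suppose $\xi$
takes $q$ values. Lemma 2, applied for fixed $Q$ with $U=\xi_Q$, gives
$$
I(\omega|_{F_3v};\xi_{Q'}\mid v,Q)\leq|F_3|\,p\log q.
$$
At a good vertex, $\varphi(\omega^v)$ has mean $\E\varphi$. By Pinsker's
inequality, the expectation in the lemma is thus at most
$2\delta+(|F_3|\,p\log q)^{1/2}+o(1)$. Take first $\delta$ and then $p$
small.
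\end{proof}

\paragraph{Corollary 1.} If $f$ is a real local observable, then
$\bar f=|V_i|^{-1}\sum_vf_v$ tends to $\int f$ in probability.

\begin{proof}
We may assume $\int f=0$ and $|f|\leq1$. Apply the Sampling Lemma to $f$.
Let $\hat f$ be $(p|V_i|)^{-1}\sum_{w\in Q\setminus\{v\}}f_w$, truncated
to $[-1,1]$. Then $\E|\hat f-\bar f|\to0$ by Chebyshev's inequality. Hence
$$
\E\bar f^2=\E f_v\bar f=\E f_v\hat f+o(1)\leq2\varepsilon+o(1).
$$
\end{proof}

Conditional entropy is a concave function of the joint law. So for local
$\alpha$ and $\beta$, Corollary 1 gives
\begin{equation}\label{concave}
\limsup_i|V_i|^{-1}\sum_{v}H(\alpha_v\mid\beta_v)\leq H(\alpha\mid\beta).
\end{equation}

\sect{The entropy of $X(b)$}

We use Kerr's definition of sofic entropy (\cite{kerr}, see also
\cite{bowen3}). An \emph{$(F,\delta)$-microstate} for an observable
$\alpha$ is a labelling $s$ of $V_i$ by values of $\alpha$ such that the
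law of $(s(gv))_{g\in F}$, for uniform $v$, is within $\delta$ of the law
of $\alpha^F$. If $\xi$ is a function of $\alpha$, each microstate induces
a labelling by values of $\xi$. Let $N_i(\xi,\alpha,F,\delta)$ be the
number of labellings so induced. Then
$$
h_\Sigma(X)=\sup_\xi h_\Sigma(\xi:X),\qquad
h_\Sigma(\xi:X)=\inf_{\alpha,F,\delta}\limsup_i
\frac{\log N_i(\xi,\alpha,F,\delta)}{|V_i|}.
$$
Kerr shows that $h_\Sigma(X)$ is unchanged if $\xi$ and $\alpha$ are
restricted to an increasing sequence of observables that together generate
the action, such as $(\theta_N)$. If $\xi$ is measurable with respect to a
factor $Y$, then clearly $h_\Sigma(Y)\geq h_\Sigma(\xi:X)$.

\paragraph{Lemma 3.} Let $\xi$ be an observable on $X(b)$. Suppose there
are local $\xi'$ with the same set of values, arbitrarily close to $\xi$,
such that $\liminf_i|V_i|^{-1}H(\xi'_{V_i})\geq\gamma$. Then
$h_\Sigma(\xi:X(b))\geq\gamma$.

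\begin{proof}
Given $\alpha,F,\delta$, choose such a $\xi'$ and a local $\alpha'$ close
to $\alpha$, so that $\xi'$ is the same function of $\alpha'$ as $\xi$ is
of $\alpha$. By Corollary 1, $\alpha'_{V_i}$ is an
$(F,\delta)$-microstate for $\alpha$ with probability tending to $1$.
Hence $H(\xi'_{V_i})\leq\log N_i(\xi,\alpha,F,\delta)+o(|V_i|)$.
\end{proof}

\paragraph{Proposition 1.} $h_\Sigma(X(b))=h$.

\begin{proof}
Write $n=|V_i|$.

\medskip

({\it i}) {\it The lower bound}. The kept forms are independent. So by
(\ref{value}), the model has Shannon entropy $n(h+o(1))$. Replacing each
symbol by its value under $\theta_N$ loses at most
$$
n\big(H(\omega(e)\mid\omega(e)1_{\{J\leq N\}},1_{\{J>N\}})
+M\log2\cdot\E[J1_{\{J>N\}}]\big).
$$
The bracket tends to $0$ as $N\to\infty$. Now apply Lemma 3 to $\theta_N$.

\medskip

({\it ii}) {\it The upper bound}. We must also count microstates whose
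environments are atypical, so that their forms have smaller rank. Let
$0<\varepsilon<\frac18$. Choose $k$ so that $4^{-k}<\varepsilon$ and
$\PP(J>k)<\varepsilon$, and $m$ so that $\PP(b\neq b_m)<\varepsilon$. Let
$N\geq k$ be any integer so large that $b_m$ is a function of translates
of $\theta_N$ and $|S^k|\,\PP(J>N)<\varepsilon$.

From a microstate for $\theta_N$ we get an environment $\omega$ and a
vector $x$ by giving level $0$ to the vertices labelled $\infty$. Let
$\PP'$ be the law of a random environment on $V_i$ in which all levels
above $N$ have been changed to $0$. For $F$ large, $\delta$ small and $i$
large, every $(F,\delta)$-microstate has the following properties:
\begin{enumerate}[(a)]
\item at most $2\varepsilon n$ vertices are labelled $\infty$;
\item $\PP'(\omega)\geq e^{-n(H(\nu)+\varepsilon)}$ and
$\sum_vJ(v)\leq n(\E J+\varepsilon)$;
\item at least $n(\kappa-3\varepsilon)$ vertices are $k$-kept;
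\item $\ell_v(x)$ equals the value of $b_m$ at $v$ for all but at most
$4\varepsilon n$ of the $k$-kept vertices $v$.
\end{enumerate}

Choose a maximal disjoint family of minimal degenerate sets of size
greater than $k$, and let $d(\omega)$ be the number of vertices in its
union. Every degenerate set of $k$-kept vertices meets this union. So the
forms of the $k$-kept vertices have rank at least
$n(\kappa-3\varepsilon)-d(\omega)$.

We bound $2^{d(\omega)}$ by a sum over all disjoint families of rooted
degenerate sets of size greater than $k$. By (\ref{cancel}), which also
holds for $\PP'$, and by Lemma 1,
$$
\sum_\omega\PP'(\omega)2^{d(\omega)}
\leq\prod_{D}\big(1+2^{(1-M)\,\mathrm{size}(D)}\big)
\leq\exp\Big(n\sum_{l>k}4^{-l}\Big)\leq e^{\varepsilon n}.
$$
Here $D$ runs over the rooted patterns of size greater than $k$.

Let $H_2$ be the binary entropy function. The exceptional sets in (a) and
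(d) can be chosen in at most $e^{2nH_2(4\varepsilon)}$ ways. Together with
$\omega$, they determine $\ell_v(x)$ for every $k$-kept $v$. This leaves
at most
$$
2^{nM(\E J+\varepsilon)-n(\kappa-3\varepsilon)+d(\omega)}
$$
choices for $x$. Summing over $\omega$ with the help of (b), we find at
most
$$
\exp\big(n(h+2H_2(4\varepsilon)+(M+5)\varepsilon)\big)
$$
microstates. This holds for all large $N$, and $\varepsilon$ was
arbitrary.
\end{proof}

\paragraph{Proposition 2.} $X(b)$ has completely positive entropy with
respect to $\Sigma$.

\begin{proof}
Let $\xi$ be a non-constant observable. It suffices to show that
$h_\Sigma(\xi:X(b))>0$. Choose a local $\beta$ with
$I(\beta;\xi)=3\gamma>0$. By the Sampling Lemma there is $p>0$ such that,
for large $i$,
$$
H(\beta_Q\mid Q)\geq p\sum_vH(\beta_v\mid Q,\beta_{Q\setminus\{v\}})
\geq p|V_i|(H(\beta)-\gamma).
$$
Every local $\xi'$ close enough to $\xi$ has
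$H(\beta\mid\xi')\leq H(\beta)-2\gamma$. So by (\ref{concave}),
$$
H(\xi'_{V_i})\geq H(\xi'_Q\mid Q)
\geq H(\beta_Q\mid Q)-p\sum_vH(\beta_v\mid\xi'_v)
\geq p|V_i|(\gamma-o(1)).
$$
Since $p$ does not depend on $\xi'$, Lemma 3 applies.
\end{proof}

Hayes \cite{hayes} proved that if an action has completely positive sofic
entropy, then its representation on the $L^2$ functions of mean zero embeds
in a multiple of the regular representation. Hence $X(b)$ is mixing. The
embedding property passes to
$$
Z=X(b)\times L^\Gamma
$$
for any standard probability space $L$. If $B,B'\subseteq Z$ and
$S^jB'\cap B=\emptyset$, we can apply the $j$th power of the averaging
operator on $S$ to $1_B$ and pair with $1_{B'}$. This gives
\begin{equation}\label{gap}
\PP(B)\,\PP(B')\leq4^{-j}.
\end{equation}

We need one more fact about $Z$: a process of small entropy is nearly
independent of the independent coordinates.

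\paragraph{Proposition 3.} Let $\Delta$ be an observable on $Z$ and let
$F\subseteq\Gamma$ be finite.
\begin{enumerate}[(i)]
\item If $\zeta$ is a local observable depending only on $\omega(e)$, then
$I(\zeta;\Delta^F)\leq H(\Delta)$.
\item If $\zeta$ is an observable depending only on the $L$-coordinate at
$e$, and $\alpha$ is an observable on $X(b)$, then
$I(\zeta;\Delta^F,\alpha)\leq H(\Delta)$.
\end{enumerate}

\begin{proof}
Add independent $L$-labels to the model. Allow local observables to depend
on finitely many labels, through a finite partition of $L$. The law of a
local observable at a uniform vertex still converges to its law on $Z$, so
(\ref{concave}) still holds. By continuity we may assume that $\Delta$ and
$\alpha$ are local.

In case (ii), the $\zeta_v$ are independent of each other and of $z$.
Lemma 2, applied given $z$, yields
$$
\sum_vI(\zeta_v;\Delta_{V_i},z)\leq\sum_vH(\Delta_v).
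$$
At a good vertex, $(\Delta^F,\alpha)_v$ is a function of
$(\Delta_{V_i},z)$. So the term on the left is at least
$H(\zeta)-H(\zeta_v\mid(\Delta^F,\alpha)_v)$. Divide by $|V_i|$ and apply
(\ref{concave}) on both sides. Case (i) is the same, without $\alpha$ and
without conditioning on $z$.
\end{proof}

\sect{The main argument}

We now choose the right hand side. The \emph{record} $[z](g)$ of an active
vertex $g$ is the concatenated word
$$
x(g)\,r(g)\,a(g)\,y(g)\,1,
$$
and the record of an inactive vertex is the zero word. At level $j$ the
last $1$ is in position $3Mj+2$. So the record determines the symbol
$z(g)$.

Let $[\omega](g)$ be the record with $x(g)$ replaced by zeros, so that
$[z](g)=x(g)+[\omega](g)$. If $e$ has level $j\geq 1$, put
$$
b_*(\omega)=f_{j,r(e)}\big(([\omega](g))_{g\in S^j}\big),
$$
and otherwise put $b_*(\omega)=0$. Let $X_*=X(b_*)$. In $X_*$, whenever
$e$ is kept and has level $j$, we have
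\begin{equation}\label{check}
f_{j,r(e)}\big(([z](g))_{g\in S^j}\big)=\langle a(e),x(e)\rangle.
\end{equation}

\paragraph{The Rigidity Lemma.} There is $\eta_0>0$ such that the
following holds for all $b$ and $L$. Let
$\pi,\pi':X(b)\times L^\Gamma\to X_*$ be factor maps, where $\pi$ leaves
all levels and seeds unchanged. If
$$
\eta=\PP\big(\pi(z)(e)\neq\pi'(z)(e)\big)<\eta_0,
$$
then $\pi=\pi'$ almost everywhere.

\begin{proof}
Suppose $0<\eta<\frac12$, and choose $j$ with $2^{-j}\leq\eta<2^{1-j}$. We
reach a contradiction when $j$ is large. All implied constants depend only
on $M$.

Let $\Delta(z)$ consist of the first $L_j$ letters of
$[\pi z](e)-[\pi'z](e)$. Records of level at most $2^j$ are not shortened
by this, and $2\,\PP(J>2^j)\leq8^{-j}$. So $\PP(\Delta\neq0)\geq2^{-j-1}$,
and (\ref{gap}) gives
$$
\PP(\Delta^{S^j}=0)\leq2^{1-j}\leq\tfrac12.
$$

Next we bound $H(\Delta)$. Let $l$ be the position of the last $1$ in
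$\Delta$, with $l=0$ if $\Delta=0$. Then $l$ is at most $5M$ times the sum
of the two levels at $e$. Since $\E J^2<\infty$, the Cauchy--Schwarz
inequality gives $\E l=O(\sqrt\eta)$. Compare with the distribution on
non-zero words that has weights $2^{1-2l}$. This gives
$$
H(\Delta)\leq H_2(\eta)+2\log2\cdot\E l=O(2^{-j/2}).
$$

Let $\zeta$ be the seed of $\pi z$ at $e$ if the level there is $j$, and a
new symbol $*$ otherwise. Consider the event
$$
B=\{\zeta\neq*\text{ and }f_{j,\zeta}(\Delta^{S^j})=1\}.
$$
If $\zeta$ and $\Delta^{S^j}$ were independent, $B$ would have probability
at least $t\rho_j/8$, by the choice of the fingerprints. By Proposition 3
(i) and Pinsker's inequality, it follows that
$$
\PP(B)\geq t\rho_j/8-O(2^{-j/4}).
$$

On the other hand, suppose that $\pi z$ and $\pi'z$ have the same symbol
at $e$, that its level is $j$, and that $e$ is kept in both. Subtracting
the two instances of (\ref{check}) gives $f_{j,\zeta}(\Delta^{S^j})=0$. A
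degenerate set that contains a vertex of level $j$ has size at least $j$.
So by (\ref{tail}),
$$
\PP(B)\leq\eta+2\cdot4^{-j}=O(2^{-j}).
$$
Since $\rho_j$ is a constant multiple of $j^{-4}$, the two estimates are
incompatible for large $j$.
\end{proof}

\begin{proof}[Proof of the Corollary.]
By section IV, $X_*$ is mixing and satisfies (i). The measurable maps from
$X_*$ to a countable set form a separable space, when the distance between
two maps is the probability that they differ. By the Rigidity Lemma with
$\pi$ the identity, the maps $z\mapsto\psi(z)(e)$ for distinct
automorphisms $\psi$ are at distance at least $\eta_0$.
\end{proof}

\paragraph{The family.} Let $\bar\Omega$ be the factor of $\Omega$
obtained by forgetting the spare bits. Let $\bar\Omega_+$ be the subset on
which $e$ is active. The orbit equivalence relation restricted to
$\bar\Omega_+$ is ergodic, so its full group contains an ergodic
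transformation $T$ (\cite{kechris2}, Theorem 3.5). Write
$T\bar\omega=\tau(\bar\omega)\bar\omega$ with $\tau(\bar\omega)\in\Gamma$.
The same formula defines $T$ on the part over $\bar\Omega_+$ of any
extension of $\bar\Omega$. For an $\F$-valued function $f$ on that part,
put $\partial f=f+f\circ T$.

Let $G=L_0(\bar\Omega_+,\F)$, a Polish group under convergence in measure.
Regard the spare bit at $e$ as a function $y$, equal to $0$ when $e$ is
inactive. For $c\in G$, let $\Phi_c:\Omega\to\Omega$ be the equivariant
map that fixes $\bar\omega$ and replaces $y$ by $\partial y+c$. Given
$\bar\omega$, the transformation $T$ arranges the active vertices in
two-sided infinite lines. Sums of consecutive independent uniform bits are
again independent and uniform. So $\Phi_c$ preserves the measure.

Define
$$
X_c=X(b_*\circ\Phi_c),\qquad\pi_c(\omega,x)=(\Phi_c\omega,x).
$$
The forms $\ell_g$ and the set of kept vertices depend only on
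$\bar\omega$. Hence $\pi_c$ is a factor map from $X_c$ onto $X_*$. By
sections II and IV, each $X_c$ is free and mixing and satisfies Theorem 1
(i).

The measure defining $X_c$ depends continuously on $c$. Indeed, for fixed
$\omega$, the law of finitely many $x(g)$ depends on only finitely many
right hand sides, and so on finitely many values $c(g\bar\omega)$.

\paragraph{Lemma 4.} $X_c$ has no Bernoulli direct factor.

\begin{proof}
As in \cite{bowen2} and \cite{abs}, the point is that a Bernoulli factor
can be perturbed slightly. Suppose $X_c=Y\times K^\Gamma$. Let
$Z=X_c\times(K\times[0,1])^\Gamma$, with new coordinates $(k'(g),u(g))$.
For $s\in[0,1]$, define a factor map $p_s:Z\to X_c$ by replacing the
$K$-coordinate at $g$ with $k'(g)$ whenever $u(g)<s$.

For $f\in L^2(X_c)$, let $f_n$ be its component of degree $n$ in the
$K$-coordinates. Then
$$
\|f\circ p_s-f\circ p_0\|_2^2=2\sum_{n\geq1}\big(1-(1-s)^n\big)\|f_n\|_2^2.
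$$
This tends to $0$ with $s$. By the Rigidity Lemma, $\pi_cp_s=\pi_cp_0$ for
some $s>0$. The same formula then shows that $\pi_c$ depends only on $Y$.
Hence $\pi_cp_1=\pi_cp_0$.

Let $B\subseteq\bar\Omega_+$ have positive measure. Almost every $T$-orbit
meets $B$, and $\pi_c$ determines $\partial y$. So $\pi_c$ and the
translates of $y1_B$ generate $X_c$. Put $\Delta=(y1_B)\circ p_1$. Then
$p_1$, and with it $k'$, is a function of $p_0$ and the translates of
$\Delta$. By Proposition 3 (ii), every observable $\zeta$ of $k'(e)$ has
$H(\zeta)\leq H(\Delta)$. This bound tends to $0$ with the measure of $B$,
so $K$ is a single atom.
\end{proof}

Define two equivalence relations on $G$ by
$$
c\,\mathbf R\,c'\iff X_c\text{ is isomorphic to }X_{c'},
\qquad
c\,\mathbf F\,c'\iff c+c'\in\partial G.
$$
Isomorphism of actions is analytic, so $\mathbf R$ is analytic. If
$c'=c+\partial f$, then replacing $y$ by $y+f$ is an isomorphism from
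$X_c$ to $X_{c'}$. So $\mathbf F\subseteq\mathbf R$.

\paragraph{Lemma 5.} The $\mathbf F$-classes are dense and meagre, and the
action $f\cdot c=c+\partial f$ of $G$ on itself is turbulent.

\begin{proof}
This is standard. Write $|d|$ for the measure of the support of $d\in G$.
Given $d$, take a Rokhlin tower for $T$ whose top and complement together
have measure less than $\varepsilon$. Let $f$ vanish on the base and off
the tower, and define it on the columns by summing $d$. Then
$|\partial f+d|<\varepsilon$, so $\partial G$ is dense.

If $\partial G$ were non-meagre, it would equal $G$ by Pettis' theorem.
Then $\partial$ would be open. Its kernel consists of the constants, so
this contradicts the existence of almost invariant sets of half the
measure.

Finally, cut the tower into thin columns. This writes $f$ as a sum of
arbitrarily small elements, with every partial sum $f'$ satisfying
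$|\partial f'|<|d|+\varepsilon$. So the local orbits of $c$ in a ball
around $c$ are dense in that ball, which is turbulence.
\end{proof}

\paragraph{Main Lemma.} Every $\mathbf R$-class is a countable union of
$\mathbf F$-classes.

\begin{proof}
Let $(c_\alpha)_{\alpha<\omega_1}$ lie in one $\mathbf R$-class, and choose
isomorphisms $\psi_\alpha:X_{c_0}\to X_{c_\alpha}$. We find
$\alpha\neq\beta$ with $c_\alpha\,\mathbf F\,c_\beta$. The maps
$$
z\mapsto\big(\pi_{c_\alpha}(\psi_\alpha z)(e),\ y(\psi_\alpha z)\big)
$$
take values in a fixed countable set. By separability, there are
$\alpha\neq\beta$ for which they differ with probability less than
$\min(\eta_0,t/2)$. Put $\psi=\psi_\beta\psi_\alpha^{-1}$. The Rigidity
Lemma gives
$$
\pi_{c_\beta}\circ\psi=\pi_{c_\alpha}.
$$
Thus $\psi$ fixes $\bar\omega$, commutes with $T$, and satisfies
$\partial(y\circ\psi)+c_\beta=\partial y+c_\alpha$. So $f=y+y\circ\psi$ has
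$\partial f=c_\alpha+c_\beta$ and $\PP(f=1)<t/2$.

Let $\varphi$ be the conditional expectation of $(-1)^f$ on
$\bar\Omega_+$. Then
$$
\varphi\circ T=(-1)^{c_\alpha+c_\beta}\varphi.
$$
The integral of $\varphi$ is positive, because $\bar\Omega_+$ has measure
$t$. By ergodicity, $|\varphi|$ is a non-zero constant. Writing the sign of
$\varphi$ as $(-1)^{f'}$ with $f'\in G$, we get
$\partial f'=c_\alpha+c_\beta$.
\end{proof}

All that remains of Theorem 1 is:

\paragraph{Theorem 1$^\prime$.} $E_0\leq_B\mathbf R$, and $\mathbf R$ is
not classifiable by countable structures.

\begin{proof}
By Lemma 5 and the Main Lemma, every $\mathbf R$-class is meagre. Being
analytic, $\mathbf R$ has the Baire property. So it is meagre in
$G\times G$ by the Kuratowski--Ulam theorem.

We use the following theorem of Becker and Kechris (\cite{bk}, proof of
3.4.5), as in \cite{tornquist}. If a meagre equivalence relation on a
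Polish space contains the orbit relation of a group of homeomorphisms with
a dense orbit, then $E_0$ is Borel reducible to it. Applied to the action
in Lemma 5, this gives $E_0\leq_B\mathbf R$.

By Hjorth's theorem (\cite{hjorth}, 3.18), a Borel assignment of countable
structures that is invariant under a turbulent action is constant up to
isomorphism on a comeagre set. No such assignment can separate the
$\mathbf R$-classes, since they are meagre.
\end{proof}

\paragraph{Remark.} The argument does not decide whether $\mathbf R$ is
Borel. Nor does it compute the Rokhlin entropy of $X_c$. That entropy is
finite and at least $h$, but the upper bound in Proposition 1 comes from
counting microstates and does not produce a small generator.

\end{document}
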